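\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\KS}{\operatorname{KS}}
\newcommand{\FS}{\mathrm{FS}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\bar}{\overline}

\begin{document}
\title[Hermitian and K\"ahler metrics of negative curvature]{Negatively curved hermitian manifolds without negatively curved K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32Q05; Secondary 53C55, 14J29}

\begin{abstract}
For each $n\ge 2$, we construct a projective manifold of dimension $n$ which carries a hermitian metric of negative holomorphic bisectional curvature, but no K\"ahler metric of nonpositive holomorphic sectional curvature. For $n=2$ it is a simply connected surface fibered over $\PP^1$, close to a fibration in which one fiber is a union of lines. Nonpositive curvature forces the fibers near this union to be small. We show that a hermitian metric can shrink them at a bounded cost in curvature, by means of an adiabatic estimate on the projectivized jet bundle of a space of equations. A K\"ahler metric has to shrink all the fibers at once, and this is incompatible with the base being rational.
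\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wu and Yau proved in \cite{WY16} that a projective manifold with a K\"ahler metric of negative holomorphic sectional curvature has ample canonical bundle, and Tosatti and Yang \cite{TY17} removed the projectivity assumption. The same conclusion was conjectured for hermitian metrics, the curvature being that of the Chern connection (see \cite{YZ19}). It has now been obtained in a preprint of Qin and Tian \cite{QT26}. So a compact hermitian manifold of negative curvature does have K\"ahler metrics, and it remains to understand whether one of them is negatively curved.

\begin{problem}
Let $X$ be a compact complex manifold with a hermitian metric of negative holomorphic sectional (resp.\ bisectional) curvature. Does $X$ carry a K\"ahler metric with the same property?
\end{problem}

Several facts point to a positive answer. For positive bisectional curvature there is no difference between the two categories, by Mori's theorem \cite{Mor79}. On a compact quotient of an irreducible bounded symmetric domain of rank at least two, every hermitian metric of nonpositive bisectional curvature is K\"ahler, by Mok's rigidity theorem \cite{Mok87}. On Kodaira surfaces, hermitian metrics of negative bisectional curvature were found by Tsai \cite{Tsa89}, and K\"ahler ones were found later by To and Yeung \cite{TY11}.

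In the other direction, the closest result we know is due to Broder and Gaussier \cite{BG26}. They construct surfaces with a hermitian metric of negative holomorphic sectional curvature whose \emph{K\"ahler--Einstein} metric does not have this property. This leaves open what happens for the other K\"ahler metrics. We show here that both forms of the problem have a negative answer, in every dimension $n\ge2$.

\subsection{Main ideas and statement of the results}

One of our estimates parallels a construction of Diverio \cite{Div09}, made on a suggestion of Demailly. On the projectivization of a hermitian bundle, the curvature of $\cO(1)$ is positive along the fibers. By compactness,
\begin{equation}\label{adiab}
\pi^*\omega+\varepsilon^2\,\Theta(\cO(1))
\end{equation}
is then a metric for $\varepsilon$ small. Diverio iterates this on the tower of projectivized jet bundles, and reads the curvature in the limit where the fibers collapse.

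We consider here a surface fibered in curves. For a K\"ahler metric, the size $\varepsilon^2$ of the fibers is a constant. For a hermitian metric, it may be a function on the base. To turn this difference into an obstruction, we let one fiber degenerate to a union of rational curves. Recall that a hermitian metric $\omega$ is \emph{pluriclosed} if $\partial\bar\partial\omega=0$; in particular, K\"ahler metrics are pluriclosed.

\begin{theorem}\label{obstruction}
Let $(X_t)$ be a smooth holomorphic family of compact connected surfaces over a disc, with K\"ahler total space $\mathfrak X$, and let $\pi\colon\mathfrak X\to\PP^1$ be holomorphic. Suppose that $\pi|_{X_0}$ has connected fibers and finitely many critical points, and that all the components of one of its fibers are rational. Then, for $t$ small, $X_t$ has no pluriclosed metric of nonpositive holomorphic sectional curvature.
\end{theorem}

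The use of a degenerate fiber as an obstruction goes back to Demailly \cite[\S8]{Dem97}. In his examples the fiber lies on the surface itself and excludes all negatively curved hermitian metrics. Here it appears only in the limit. Our main task is to show that hermitian metrics can survive for every small $t\ne0$.

\subsubsection{Negatively curved complete intersections}\label{mohsen}

Negative curvature will be supplied by the following theorem of Mohsen \cite{Moh22}. \emph{Let $M$ be a projective manifold of dimension $m$, with an ample line bundle $L$ and a hermitian metric, and suppose that $m\ge 4d-1$. For all large $e$, there is a submanifold of dimension $d$, cut out transversally by $m-d$ sections of $L^{\otimes e}$, on which the induced metric has negative holomorphic bisectional curvature.}

We apply it to get a threefold fibered in curves over $\PP^2$. Over a rational curve of degree $N$, this threefold gives a surface with a reserve of negativity proportional to $N$. We then alter the equations of the surface near one fiber, so as to create an almost degenerate fiber. The tangent bundles of all the altered pieces come from a single bundle, defined over the projectivized tangent bundle of a space of equations. There, compactness gives, as in \eqref{adiab}, a bound for the loss of curvature which depends neither on $N$ nor on $t$. For $N$ large, a conformal factor from the base transfers the reserve to the place where it is needed.

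\begin{theorem}\label{main}
For every $n\ge2$ there is a projective manifold $X$ of dimension $n$ such that
\begin{itemize}
\item $X$ has a hermitian metric of negative holomorphic bisectional curvature;
\item $X$ has no K\"ahler metric, and even no pluriclosed metric, of nonpositive holomorphic sectional curvature.
\end{itemize}
For $n=2$, one can take a simply connected complete intersection in $\PP^1\times\PP^{10}$.
\end{theorem}

\section{Relatively negative metrics}

Let $(E,h)$ be a hermitian holomorphic vector bundle on a complex manifold $M$, and put $\theta_h(v,\xi)=\langle\Theta(h)(v,\bar v)\xi,\xi\rangle$. We identify real $(1,1)$-forms with hermitian quadratic forms. Given such a form $\beta$, we write
$$
\Theta(h)<\beta\quad\text{if}\quad\theta_h(v,\xi)<\beta(v)\,|\xi|_h^2\quad\text{for all $v\ne0$, $\xi\ne0$},
$$
and we call $h$ \emph{negative} if $\Theta(h)<0$. For $E=T_M$, this is negativity of the holomorphic bisectional curvature. The holomorphic sectional curvature has the sign of $\theta_h(v,v)$.

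If $\gamma(\zeta)$ is a germ of holomorphic curve and $\xi(\zeta)$ a holomorphic section of $\gamma^*E$, then
\begin{equation}\label{bochner}
\frac{\partial^2}{\partial\zeta\,\partial\bar\zeta}\,|\xi|_h^2=|\nabla\xi|_h^2-\theta_h(\gamma',\xi).
\end{equation}
Hence $-\theta_h(\gamma'(0),\xi_0)$ is the minimum of the left hand side at $0$, over all $\xi$ with $\xi(0)=\xi_0$. It follows that an inequality $\Theta(h)<\beta$ passes to subbundles and to pull-backs by immersions, and that a sum of negative metrics is negative (cf.\ \cite{Wu73}). Recall also that
\begin{equation}\label{conformal}
\Theta(h)<\beta\quad\Longrightarrow\quad\Theta(e^{\varphi}h)<\beta-i\partial\bar\partial\varphi.
\end{equation}

Now let $p\colon M\to S$ be a proper holomorphic map of manifolds, and $\omega_S$ a hermitian metric on $S$. We say that $h$ is \emph{relatively negative} if $\theta_h(v,\xi)<0$ for all nonzero $v\in\ker dp$ and all $\xi\ne0$.

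\begin{lemma}\label{relative}
\begin{enumerate}
\item If $h$ is relatively negative at the points of one fiber, it is so over a neighborhood of the corresponding point of $S$.
\item Let $(\chi_i)$ be a partition of unity on $S$, and let $h_i$ be relatively negative over a neighborhood of the support of $\chi_i$. Then $\sum(\chi_i\circ p)\,h_i$ is relatively negative.
\item If $h$ is relatively negative over a compact set $K\subset S$, then $\Theta(h)<A\,p^*\omega_S$ over $K$ for some $A>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $Z$ of pairs of unit vectors with $\theta_h(v,\xi)\ge0$ is closed, hence proper over $S$. Therefore $Z\cap\{dp(v)=0\}$ has closed image in $S$, which gives (1). In (3), the function $p^*\omega_S(v)$ has a positive lower bound on the part of $Z$ over $K$, so the inequality holds there for $A$ large; outside $Z$ it is trivial. For (2), observe that if $dp(\gamma'(0))=0$, then the first derivatives and the Laplacian of $\chi_i\circ p\circ\gamma$ vanish at $0$, and apply \eqref{bochner}.
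\end{proof}

On the bundle $P(E)$ of lines, the curvature of $\cO(1)$ is the Fubini--Study form of the fibers minus $\theta_h$ (see \cite[\S3]{Div09}). Thus (3) is the positivity of the form \eqref{adiab} for the fibration $P(E)\to S$, with $\varepsilon^2=1/A$.

\section{From a fiber to its neighborhood}

Two classical results on smooth compact curves will be used. A vector bundle is ample if and only if all its nonzero quotient bundles have positive degree \cite{Har71}. The dual of an ample bundle has a negative metric \cite{Ume73,CF90}.

In this section, $p\colon M\to S$ is as above and $C=p^{-1}(s)$ is a curve with smooth branches. We assume that $p$ is a submersion along $C$ outside a finite set $\Sigma$, and we call $\nu\colon\tilde C\to C$ the normalization.

\begin{lemma}\label{fiber}
Let $E$ be a vector bundle near $C$ such that $\nu^*E^*$ is ample. Then $E$ has a relatively negative metric over a neighborhood of $s$.
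\end{lemma}

\begin{proof}
Let $h_1$ be a negative metric on $\nu^*E$. Let $h_2$ be a smooth hermitian form on $E$ which is a negative metric near the closure of a small neighborhood $U$ of $\Sigma$ in $M$; for instance, cut off $e^{|z|^2}$ times a flat metric.

Let $f$ be the canonical section of $\cO_{\tilde C}(\nu^{-1}\Sigma)$, and fix a smooth metric on this line bundle. For $\epsilon,\delta>0$ put
$$
\psi_\delta=\exp\bigl(\epsilon\,\widetilde{\max}(\log\|f\|^2,\log\delta)\bigr),
$$
where $\widetilde{\max}$ is a regularized maximum. Thus $\psi_\delta=\delta^\epsilon$ near $\nu^{-1}\Sigma$, and $\psi_\delta=\|f\|^{2\epsilon}$ where $\|f\|^2\ge3\delta$. Moreover $i\partial\bar\partial\log\psi_\delta\ge-\epsilon\,\omega_{\tilde C}$ for a fixed metric $\omega_{\tilde C}$. By \eqref{conformal}, we can fix $\epsilon$ so small that $\psi_\delta h_1$ is negative for all $\delta$. Consider on $\tilde C$ the form
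$$
h=\psi_\delta h_1+(\eta\,\nu^*h_2-\delta^\epsilon h_1).
$$
Outside $\nu^{-1}U$, it is a $C^2$-small perturbation of $\|f\|^{2\epsilon}h_1$ when $\eta$ and $\delta$ are small, and hence a negative metric. Fix such an $\eta>0$. Since $\nu$ is an immersion, the term in brackets is a negative metric on $\nu^{-1}\bar U$ for $\delta$ small. So $h$ is a negative metric on all of $\tilde C$.

The difference $h-\eta\,\nu^*h_2$ vanishes near $\nu^{-1}\Sigma$. Therefore $h$ extends to a smooth metric on $E$ near $C$, equal to $\eta h_2$ near $\Sigma$. At the points of $\Sigma$ it is negative, and at the other points of $C$ we have $\ker dp=T_C$. We conclude by Lemma \ref{relative}(1).
\end{proof}

At the degenerate fiber, ampleness will hold only for a subsheaf of the cotangent bundle. The next lemma brings us back to vector bundles.

\begin{lemma}\label{sheaf}
Suppose that $\Sigma$ meets every component of $C$. Let $\cE$ be a coherent sheaf near $C$ such that $\cE|_C$ is locally free of rank $k$ outside $\Sigma$, and such that $E=\nu^*\cE/\mathrm{torsion}$ is ample. Then, near $C$, the sheaf $\cE$ is a quotient of a vector bundle $F$ with $\nu^*F$ ample.
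\end{lemma}

\begin{proof}
Choose small disjoint balls $U_x$ around the points $x\in\Sigma$, and on each of them a column $g^x$ of $r$ generators of $\cE$, with $r\ge k$ independent of $x$. Set $\tilde E=E\oplus H^{\oplus(r-k)}$, where $H$ is an ample line bundle on $\tilde C$. On each branch through $x$, the surjection $\cO^r\to E$ given by $g^x$ splits and has free kernel. So $g^x$ lifts to a frame of $\tilde E$ over $\nu^{-1}U_x$.

Let $C'$ be obtained from $C$ by removing much smaller closed balls around $\Sigma$. This is a smooth Stein curve, on which $E$ and $H$ are trivial. By \cite{Siu76}, it has arbitrarily small Stein neighborhoods $U'$, and we may assume that $U'\cap C=C'$. Choose a frame of $\tilde E$ on $C'$ adapted to the direct sum. By Cartan's Theorem B, its projection to $E$ lifts to a column $g'$ of $r$ sections of $\cE$ on $U'$. After shrinking $U'$, these generate $\cE$, by Nakayama's lemma.

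On $C'\cap U_x$ the two frames of $\tilde E$ differ by an invertible matrix $a$. Extend $a$ holomorphically to the Stein set $U'\cap U_x$. Then $g^x-a\,g'$ has entries in $\mathcal I_C\cE$. Since $g'$ gives a surjection $\mathcal I_C^{\oplus r}\to\mathcal I_C\cE$, we can correct $a$ by a matrix vanishing on $C$ so that $g^x=a\,g'$. After a slight shrinking of the covering, $a$ is invertible on the overlaps in a thin neighborhood of $C$. These matrices define a bundle $F$, the columns $g^x$, $g'$ define a surjection $F\to\cE$, and $\nu^*F\simeq\tilde E$.
\end{proof}

\section{Collapse of the fibers and proof of Theorem \ref{obstruction}}

Fix a K\"ahler form $\omega$ on $\mathfrak X$, and assume that the fiber with rational components is $F_0=\pi^{-1}(0)\cap X_0$. Suppose that $t_j\to0$ and that $\omega_j$ is a pluriclosed metric of nonpositive holomorphic sectional curvature on $X_{t_j}$. Rescale $\omega_j$ so that its maximum on $\omega$-unit vectors is $1$. For $v\in T_{X_0}$ define
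$$
m(v)=\sup\Bigl\{\limsup_{j\to\infty}\omega_j(v_j)\Bigm| v_j\in T_{X_{t_j}},\ v_j\to v\Bigr\}.
$$
This function is upper semicontinuous, $m(\lambda v)=|\lambda|^2m(v)$, and $0\le m\le\omega$. By compactness, $m(v)=1$ for some unit vector $v$. We shall prove that $m\equiv0$.

\subsubsection*{First step} \emph{For every holomorphic curve $\gamma$ in $X_0$, the function $m(\gamma')$ is subharmonic.}

Work in a chart in which the family is a product. Given vectors $v_j\to\gamma'(0)$, based at points $x_j$, consider in $X_{t_j}$ the curves
$$
\gamma_j(\zeta)=\gamma(\zeta)+(x_j-\gamma(0))+\zeta\,(v_j-\gamma'(0)).
$$
By \eqref{bochner}, the functions $\omega_j(\gamma_j')$ are subharmonic, and they are uniformly bounded. Fatou's lemma gives the mean value inequality for $m(\gamma')$ on small circles.

In particular, if $\gamma$ is defined on $\PP^1$, then $m(\gamma')$ is a nonnegative subharmonic function on $\C$ which is $O(|\zeta|^{-4})$, so it vanishes. Hence $m=0$ on the tangent lines of $F_0$ at its smooth points.

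\subsubsection*{Second step} \emph{All the fibers collapse.}

The difference of two fibers of $X_{t_j}\to\PP^1$ is the divisor of a meromorphic function. Since $\partial\bar\partial\omega_j=0$, the Poincar\'e--Lelong formula shows that all the fibers have the same $\omega_j$-area $a_j$. We compute it on the fiber $F_j$ over $0$.

Given $\epsilon>0$, choose a neighborhood $U$ of the critical points such that $F_0\cap\bar U$ has $\omega$-area less than $\epsilon$. Outside $U$, the curves $F_j$ converge smoothly to $F_0$. By the first step, the $\omega_j$-area of $F_j\setminus U$ therefore tends to zero. The total $\omega$-area of $F_j$ equals that of $F_0$, so $F_j\cap U$ has $\omega$-area at most $2\epsilon$ for $j$ large. As $\omega_j\le\omega$, we get $a_j\to0$.

\subsubsection*{Third step} \emph{The limit comes from the base.}

Let $y$ be the affine coordinate of $\PP^1$. Near a point of a smooth fiber of $X_0$, take coordinates $(z,y,t)$ on $\mathfrak X$. The function $\omega_j(\partial_z)$ is subharmonic in $z$, and its integral in $z$ is $O(a_j)$. So it tends to zero locally uniformly. By the Cauchy--Schwarz inequality, $m=\phi\,|dy|^2$ on the union of the smooth fibers over $\C$, for an upper semicontinuous function $\phi$.

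Apply the first step to $\zeta\mapsto(z+\zeta,y+\epsilon\zeta)$, divide the mean value inequality by $\epsilon^2$, and let $\epsilon\to0$. By upper semicontinuity, $\phi$ is subharmonic along the smooth fibers. These are compact and connected, so $\phi=\phi(y)$.

Since the critical set is finite, $\pi|_{X_0}$ has a local section $\gamma$ near every point of $\PP^1$, and $\phi=m(\gamma')$ away from the critical values. Thus $\phi$ extends to a subharmonic function on $\C$ which is $O(|y|^{-4})$ at infinity, and $\phi=0$.

Finally, every nonzero $v\in T_{X_0}$ is the derivative at $0$ of a germ $\gamma$ not contained in a fiber. For $\zeta\ne0$ small, $\gamma(\zeta)$ lies on a smooth fiber over $\C$. The mean value inequality gives $m(v)=0$. This contradiction proves Theorem \ref{obstruction}.\qed

\section{A special choice of equations}

Let $\omega_\FS$ be the Fubini--Study form which gives area $1$ to a line. We apply Mohsen's theorem to $\PP^2\times\PP^{10}$, with the product metric and $L=\cO(1,1)$. We get an integer $e\ge3$ and a smooth threefold $\mathcal X$, cut out by nine equations of bidegree $(e,e)$, whose induced metric $g$ satisfies
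\begin{equation}\label{kappa}
\Theta(g)<-\kappa\,\mathrm{pr}_1^*\omega_\FS
\end{equation}
for some $\kappa>0$. These data are fixed from now on.

Put $\A=H^0(\PP^{10},\cO(e))^{\oplus9}$, and let $C_\sigma$ be the zero scheme of $\sigma\in\A$. The equations of $\mathcal X$ form a homogeneous map $\sigma^\flat\colon\C^3\to\A$ of degree $e$. Choose coordinates on $\PP^2$ so that the points $[1:y:0]$, $|y|\le3$, are regular values of $\mathcal X\to\PP^2$, and set
$$
b_0(y)=\sigma^\flat(1,y,0).
$$

\subsection{Smooth and nodal fibers}

If $C_\sigma$ is a smooth curve and $\dot\sigma\in\A$, let $\KS(\dot\sigma)\in H^1(T_{C_\sigma})$ be the Kodaira--Spencer class of the deformation $\sigma+y\dot\sigma$. We call the pair $(\sigma,\dot\sigma)$ \emph{good} in either of the following two cases:
\begin{itemize}
\item $C_\sigma$ is a smooth curve and $\KS(\dot\sigma)\ne0$;
\item $C_\sigma$ is a curve whose only singularity is a node $x$, and $\dot\sigma(x)$ is not in the image of $d\sigma_x$.
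\end{itemize}
In both cases the surface $\{\sigma+y\dot\sigma=0\}$ is smooth along $C_\sigma$. Let $\Omega$ be the restriction of its cotangent bundle to $C_\sigma$.

\begin{lemma}\label{good}
If $(\sigma,\dot\sigma)$ is good, then $\nu^*\Omega$ is ample. For $C_\sigma$ smooth, the map $\KS$ has rank at least $2$. The pairs which are not good lie in an algebraic subset of codimension at least $2$ of $\A^2$.
\end{lemma}

\begin{proof}
Write $C=C_\sigma$. Its dualizing sheaf $K_C=\cO_C(9e-11)$ is very ample. If $C$ is smooth, we have an extension
$$
0\to\cO_C\to\Omega\to K_C\to0
$$
whose class is $\KS(\dot\sigma)$. A quotient line bundle of $\Omega$ receives a nonzero map from $\cO_C$ or from $K_C$. So it has positive degree, unless it splits the extension. Hence $\Omega$ is ample if and only if $\KS(\dot\sigma)\ne0$.

If $C$ has one node, it is irreducible: it is connected, and a separating node would be a base point of $K_C$. Let $x_1,x_2\in\tilde C$ be the points over the node. The section $dy$ of $\nu^*\Omega$ has simple zeros there, whence
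$$
0\to\cO_{\tilde C}(x_1+x_2)\to\nu^*\Omega\to K_{\tilde C}\to0.
$$
Both line bundles have positive degree, so $\nu^*\Omega$ is ample.

Let $C$ be smooth. It is projectively normal, so $\A$ maps onto $H^0(N_C)=H^0(\cO_C(e))^{\oplus9}$, which has dimension at least $9\,h^0(\cO_C(2))=9\cdot66$. The kernel of $\KS$ on $H^0(N_C)$ is the image of $H^0(T_{\PP^{10}}|_C)$. By projective normality again, $H^0(K_C(-1))\otimes H^0(\cO_C(1))\to H^0(K_C)$ is onto. Serre duality and the Euler sequence then give $h^0(T_{\PP^{10}}|_C)=120$. This proves the assertion on the rank.

At a given point of $\PP^{10}$, the conditions $\sigma(x)=0$ and $\operatorname{rank}d\sigma_x\le8$ have codimension $9+2=11$. That the singularity is not a node is a further condition on the $2$-jet. Since $e\ge3$, the $2$-jet at one point, or the $1$-jets at two points, can be prescribed freely. So the singular $C_\sigma$ have codimension at least one, and outside codimension two they have a single node. For such a curve, failure of goodness is one more condition on $\dot\sigma$. For a smooth curve, it is at least two conditions.
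\end{proof}

\subsection{The family and its projectivized jet bundle}\label{family}

Let $P_i,Q_i$, $1\le i\le9$, be general linear forms on $\PP^{10}$, and put
$$
\sigma^0=(P_1^e-Q_1^e,\dots,P_9^e-Q_9^e),\qquad C^0=C_{\sigma^0}.
$$
The curve $C^0$ is the union of the $e^9$ lines $\{P_i=\lambda_iQ_i,\ 1\le i\le 9\}$, where $\lambda_i^e=1$. On each of these lines there are nine distinct singular points $x_1,\dots,x_9$ of $C^0$, where $x_i$ is given by $P_i=Q_i=0$. In an affine chart around $x_i$, the functions $P_i$, $Q_i$ and $\sigma^0_l$, $l\ne i$, are local coordinates. Thus $C^0$ consists there of $e$ concurrent lines in a plane.

Choose $\alpha,\alpha'\in\A$ such that
\begin{enumerate}
\item[(a)] the component $\alpha_i$ does not vanish at $x_i$, for every line of $C^0$ and every $i$;
\item[(b)] for every $Y\in\C^*$, the value and the derivative at $Y$ of the polynomial $\sigma^0+Y\alpha+Y^{e-1}\alpha'+Y^eb_0(0)$ form a good pair;
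\item[(c)] on $C_{b_0(0)}$, the classes $\KS(\alpha')$ and $\KS(b_0'(0))$ are linearly independent.
\end{enumerate}
A general choice works. Indeed, for fixed $Y\ne0$, the pair in (b) is the image of $(\alpha,\alpha')$ by an affine automorphism of $\A^2$, so Lemma \ref{good} applies. As for (c), the part of $\mathcal X$ over the disc $\{[1:y:0]\}$ is negatively curved, so its cotangent bundle is ample on each fiber. Hence
\begin{equation}\label{ksb}
\KS(b_0'(y))\ne0\quad\text{for $|y|\le3$},
\end{equation}
and we use the fact that $\KS$ has rank at least two. Finally, set
$$
\hat\alpha=(0,0,0,\alpha_4,\dots,\alpha_9).
$$

Let $B=\A\times\PP^1\times\C$, with coordinates $(b,Y,t)$, and put $Z=1/Y$. We define a family $p\colon\cC\to B$ in $B\times\PP^{10}$ by
\begin{equation}\label{equation}
\sigma^0+t\hat\alpha+Y\alpha+Y^{e-1}\alpha'+Y^eb=0.
\end{equation}
Near $Y=\infty$ this reads $b+Z\alpha'+O(Z^2)=0$.

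Consider the directed manifold $(B,V)$, where $V=\ker dt$, and its first projectivized jet bundle $\tilde B=P(V)$. A point of $\tilde B$ is a point of $B$ together with a line $\ell\subset V$. Let $\tilde p\colon\tilde\cC\to\tilde B$ be the pull-back of the family. On $\tilde\cC$ define
$$
\cT_{(x,\ell)}=\{\xi\in T_{\cC,x}\mid dp(\xi)\in\ell\}.
$$
Suppose that the derivatives of \eqref{equation} along $\ell$ and along $\PP^{10}$ have together rank $9$. This is an open condition, which we call \emph{transversality}. Where it holds, $\tilde\cC$ is smooth and $\cT$ is a bundle of rank two. Moreover, the restriction of $\cC$ to an immersed curve tangent to $\ell$ is a smooth surface, whose tangent bundle is the pull-back of $\cT$ by the lifting of the curve to $\tilde B$.

We shall work near the compact set $K=K_1\cup K_2\cup K_3\subset\tilde B$, where
$$
\begin{aligned}
K_1&=\bigl\{(b_0(y),\infty,0;[b_0'(y)\,\partial_b])\bigm| |y|\le2\bigr\},\\
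K_2&=\bigl\{(b_0(0),\infty,0;[\mu\,b_0'(0)\,\partial_b-\partial_Z])\bigm|\mu\in\PP^1\bigr\},\\
K_3&=\bigl\{(b_0(0),Y,0;T_{\PP^1,Y})\bigm| Y\in\PP^1\bigr\}.
\end{aligned}
$$
Let $s_0$ be the point $Y=0$ of $K_3$. By \eqref{ksb}, (c) and (b), every other point of $K$ corresponds to a good pair. The fiber over $s_0$ is $C^0$, and transversality holds along it by (a). So transversality holds over a neighborhood of $K$.

\subsection{The fiber made of lines}

Near $s_0$, let $\Delta\subset\tilde\cC$ be the preimage of $\{Y=t=0\}$. It is the product of $\{Y=t=0\}$ with $C^0$. Along $\Delta$, the tangent bundles of the lines of $C^0$ are contained in $\cT$. Let $\cE\subset\cT^*$ be the coherent subsheaf of sections which vanish on all of them. Thus $\cE=\cT^*$ outside $\Delta$.

\begin{lemma}\label{lines}
On the fiber $C^0$ over $s_0$, the sheaf $\cE|_{C^0}$ is locally free of rank $3$ outside the singular points. For each line $L\subset C^0$, the bundle $E=\cE|_L/\mathrm{torsion}$ is ample.
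\end{lemma}

\begin{proof}
Near a point of $L$ which is smooth on $C^0$, let $u$ be a function which restricts to a coordinate on $L$. Then $dY,du$ is a frame of $\cT^*$, and
$$
\cE=\cO\,dY\oplus(Y,t)\,du.
$$
So $\cE|_L$ is free there, with basis $dY$, $Y\,du$, $t\,du$. Let $E''$ be the image of $E$ in $\cT^*|_L$, and $E'$ the kernel. Then $E''$ is a line bundle with the nonzero section $dY$. Outside $x_1,\dots,x_9$ we have
\begin{equation}\label{kernel}
E'=K_L\cdot Y\oplus K_L\cdot t,
\end{equation}
and the right hand side is contained in $E'$ everywhere.

We now look at $x_i$. In an affine chart, choose independent linear combinations $u,w$ of $P_i,Q_i$ such that $w=0$ on $L$ and
$$
f:=P_i^e-Q_i^e=u^{e-1}w+O(w^2).
$$
By (a), the functions $u,w,b,t$ are coordinates on $\cC$, so that $du,dw$ is a frame of $\cT^*$. The $i$-th equation \eqref{equation} is
\begin{equation}\label{local}
f=-\alpha_iY-\hat\alpha_it+O(Y^2).
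\end{equation}
The forms $df$ and $\vartheta=u\,dw-w\,du$ vanish on the $e$ lines through $x_i$, and so they are sections of $\cE$.

In $\cT^*|_L$ we have $\vartheta=u\,dw$ and, by \eqref{local}, $dY=-u^{e-1}dw/\alpha_i$. As a section of $E''$, therefore, $dY$ vanishes at $x_i$ to order at least $e-2>0$. Hence $\deg E''>0$.

At the points of $L\setminus\{x_i\}$ near $x_i$, the form $dw$ belongs to $\cE$, and $dw$, $w\,du$, $t\,du$ is a basis of $\cE|_L$. In this basis $df=u^{e-1}dw+(e-1)u^{e-2}\,w\,du$. It follows that, in $E$,
$$
df-u^{e-2}\vartheta=e\,u^{e-2}\,w\,du=\frac eu\,f\,du=-e\,(\alpha_iY+\hat\alpha_it)\,\frac{du}u.
$$
This is a section of $E'$ near $x_i$. By the choice of $\hat\alpha$, the sheaf $E'$ contains $Y\,du/u$ if $i\le3$, and $(Y+t)\,du/u$ if $i\ge4$. Together with \eqref{kernel}, this gives
$$
E'\supset K_L(x_1+x_2+x_3)\cdot Y\ \oplus\ K_L(x_4+\dots+x_9)\cdot(Y+t)\simeq\cO(1)\oplus\cO(4).
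$$
A bundle on $\PP^1$ with an ample subsheaf of full rank is ample. So $E'$ and $E''$ are ample, and hence so is $E$.
\end{proof}

\begin{proposition}\label{universal}
Let $\omega_{\tilde B}$ be a hermitian metric on $\tilde B$. There are a compact neighborhood $K'$ of $K$, a constant $A$, and a smooth metric $h$ on $\cT$ over $K'\setminus\{Y=t=0\}$, such that
$$
\Theta(h)<A\,\tilde p^{\,*}\omega_{\tilde B}.
$$
\end{proposition}

\begin{proof}
By Lemmas \ref{lines} and \ref{sheaf}, over a neighborhood of $s_0$ there is a surjection $F\to\cE$ with $\nu^*F$ ample. Lemma \ref{fiber} gives a relatively negative metric on $F^*$. By Lemma \ref{relative}(3), it satisfies an inequality of the required form over a compact neighborhood of $s_0$. Outside $\Delta$, the bundle $\cT$ is a subbundle of $F^*$. It inherits a metric $h_0$ which satisfies the same inequality, with the same constant.

Near any other point of $K$, Lemmas \ref{good} and \ref{fiber} give a relatively negative metric on $\cT$. Take the corresponding neighborhoods disjoint from $\{Y=t=0\}$, and glue by a partition of unity from $\tilde B$, in such a way that $h=h_0$ over an open neighborhood $U$ of $s_0$. By Lemma \ref{relative}(2), $h$ is relatively negative. Since $K$ meets $\{Y=t=0\}$ only at $s_0$, we can choose $K'$ so that the compact set $K'\setminus U$ avoids $\{Y=t=0\}$. Over this set we apply Lemma \ref{relative}(3).
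\end{proof}

\section{Proof of Theorem \ref{main}}

Let $c(y)$ be a triple of polynomials which defines an immersion $c\colon\PP^1\to\PP^2$ of degree $N$, transverse to $\mathcal X\to\PP^2$. For each $N$, such triples are dense among the triples of degree at most $N$. Indeed, a general one is an immersion, and a general translate by $\mathrm{GL}_3(\C)$ is transverse, by Kleiman's theorem \cite{Kle74}.

Put $b(y)=\sigma^\flat(c(y))$. For $\rho\ne0$, let $X_{\rho,t}\subset\PP^1\times\PP^{10}$ be defined by the nine equations of bidegree $((N+1)e,e)$
\begin{equation}\label{surface}
y^e\,b(y)+\rho\,y^{e-1}\alpha'+\rho^{e-1}y\,\alpha+\rho^e(\sigma^0+t\hat\alpha)=0,
\end{equation}
and let $\pi$ be its projection to $\PP^1$. This is the family \eqref{equation} along the immersed curve $y\mapsto(b(y),y/\rho,t)$. In the space of equations, we have attached to $b$ a rational curve which leads to $\sigma^0+t\hat\alpha$, and smoothed the union, as in the theory of rationally connected varieties \cite{KMM92}. We call $g_c$ the metric induced by $c^*\omega_\FS+\omega_\FS$ on any submanifold of $\PP^1\times\PP^{10}$.

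\subsection{Curvature over the disc}

We say that $(c,\rho,t)$ is \emph{$\eta$-small} if $|\rho|$, $|t|$ and $\sup_{|y|\le3}|c(y)-(1,y,0)|$ are less than $\eta$.

\begin{proposition}\label{disc}
There are constants $\eta,A_0>0$, independent of $N$, with the following property. If $(c,\rho,t)$ is $\eta$-small, then the equations \eqref{surface} have maximal rank on $X_{\rho,t}$ over $\{|y|\le2\}$. If moreover $t\ne0$, then this part of $X_{\rho,t}$ has a hermitian metric $h'$, equal to $g_c$ near $\{|y|=2\}$, such that
$$
\Theta(h')<\pi^*\beta,\qquad\int_{|y|\le2}\beta\le A_0,
$$
for a smooth real $(1,1)$-form $\beta$ on the disc.
\end{proposition}

\begin{proof}
Let $j\colon\{|y|\le2\}\to\tilde B$ be the lifting of the curve $(b(y),y/\rho,t)$. Setting $Y=y/\rho$, $Z=\rho/y$ and $\mu=y^2/\rho$, we have in the two charts
\begin{equation}\label{lift}
j=\bigl(b,Y,t;[\rho\,b'\,\partial_b+\partial_Y]\bigr)=\bigl(b,Z,t;[\mu\,b'\,\partial_b-\partial_Z]\bigr).
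\end{equation}
As $\eta\to0$, the map $b$ tends to $b_0$ on $\{|y|\le2\}$, together with its derivatives. In particular $b'$ stays away from zero, by \eqref{ksb}.

We claim that $j$ takes its values in $K'$ for $\eta$ small. Fix $R$ large. If $|y|\le1/R$ and $|Y|\ge R$, then $j(y)$ is close to $K_2$. If $|Y|\le R$, the first expression shows that $j(y)$ approaches $K_3$ uniformly as $\eta\to0$. If $|y|\ge1/R$, then $Z\to0$ and $\mu\to\infty$, so $j(y)$ approaches $K_1$. This proves the claim, and the first assertion follows by transversality.

Next, the area $\int j^*\omega_{\tilde B}$ is uniformly bounded. On $\{|Y|\le1\}$, the first expression in \eqref{lift} has bounded derivative in $Y$. On the rest of the disc, the second one is a fixed holomorphic function of $(b,b',Z,\mu,t)$, and this point stays in a fixed compact subset of $\A\times(\A\setminus\{0\})\times\C\times\PP^1\times\C$. The maps $b$ and $b'$ have bounded derivatives, $Z$ is injective with $|Z|\le1$, and $\mu$ has degree two. Each of them therefore has bounded area.

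For $t\ne0$, the curve $j$ avoids $\{Y=t=0\}$. It is covered by an immersion of the surface into $\tilde\cC$, which pulls $\cT$ back to the tangent bundle. So Proposition \ref{universal} gives a metric $h_j$ with $\Theta(h_j)<A\,\pi^*j^*\omega_{\tilde B}$. Fix a smooth function $0\le\chi\le1$, equal to $1$ near $\{|y|\le1\}$ and with compact support in $\{|y|<2\}$, and set
$$
h'=\chi(y)\,h_j+(1-\chi(y))\,g_c.
$$
Over the annulus $\{1\le|y|\le2\}$, as $\eta\to0$, the surface converges smoothly to $\{b_0(y)=0\}$. The metrics $h_j$ and $g_c$ converge smoothly to two fixed relatively negative metrics on it. By Lemma \ref{relative}(2) and (3), the limit of $h'$ satisfies $\Theta<A_1\,i\,dy\wedge d\bar y$ for some $A_1>0$. This strict inequality persists for $\eta$ small. We can take $\beta=A\,j^*\omega_{\tilde B}+A_1\,i\,dy\wedge d\bar y$.
\end{proof}

\subsection{The case of surfaces}

We choose $N$, $c$, $\rho$ and $t$, in this order. Take $N$ with $\kappa(N-1)>A_0$. Then take $c$ of degree $N$, within $\eta$ of $(1,y,0)$ on $\{|y|\le3\}$, and so close to it that $\int_{|y|\le2}c^*\omega_\FS\le1$.

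The surface $X^\flat=\{b(y)=0\}\subset\PP^1\times\PP^{10}$, with equations of bidegree $(Ne,e)$, is smooth and is immersed in $\mathcal X$. By \eqref{kappa}, we have on it
\begin{equation}\label{outside}
\Theta(g_c)<-\kappa\,\pi^*c^*\omega_\FS.
\end{equation}
Over the compact set $\{1\le|y|\le\infty\}$, the equations \eqref{surface} divided by $y^e$ tend to those of $X^\flat$ as $\rho\to0$, uniformly for $|t|<\eta$. Fix $0<|\rho|<\eta$ so small that, over this set, they have maximal rank on $X_t:=X_{\rho,t}$ and \eqref{outside} holds on $X_t$. By Proposition \ref{disc}, the $X_t$, $|t|<\eta$, form a smooth family of complete intersections of ample divisors. They are connected and simply connected, by the Lefschetz theorem.

Let $t\ne0$, and extend $h'$ by $g_c$ over $\{|y|\ge2\}$. We have
$$
\int_{|y|\le2}\beta-\kappa\int_{|y|\ge2}c^*\omega_\FS\le A_0-\kappa(N-1)<0.
$$
So there is a smooth form $\tilde\beta$ on $\PP^1$, with zero integral, such that $\tilde\beta\ge\beta$ on $\{|y|\le2\}$ and $\tilde\beta\ge-\kappa\,c^*\omega_\FS$ on $\{|y|\ge2\}$. Write $\tilde\beta=i\partial\bar\partial\varphi$. Since $\Theta(h')<\pi^*\tilde\beta$, formula \eqref{conformal} shows that
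$$
e^{\varphi\circ\pi}\,h'
$$
is a hermitian metric of negative holomorphic bisectional curvature on $X_t$.

It remains to check the hypotheses of Theorem \ref{obstruction}. The total space is K\"ahler, being a submanifold of $\PP^1\times\PP^{10}\times\{|t|<\eta\}$. The fiber of $X_0$ over $y=0$ is the union of lines $C^0$. Suppose that $\pi|_{X_0}$ had an irreducible curve $\Gamma$ of critical points; it would lie in a fiber. Along $\Gamma$, the differential $T_{\PP^{10}}\to\cO(e)^{\oplus9}$ of the equations would not be onto, while it becomes onto when the derivative along $\PP^1$ is added. Its cokernel would then be a trivial line bundle on $\Gamma$, and also a quotient of $\cO(e)^{\oplus9}$, which is absurd. So the critical set is finite. The fibers are therefore complete intersection curves in $\PP^{10}$, and they are connected.

By Theorem \ref{obstruction}, for $t\ne0$ small the surface $X_t$ has both the properties stated in Theorem \ref{main}.

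\subsection{End of the proof}

A pluriclosed metric of nonpositive holomorphic sectional curvature restricts to a metric of the same kind on every submanifold. So the general case follows by induction from the next lemma.

\begin{lemma}
A projective manifold $X$ with a hermitian metric of negative bisectional curvature is a hypersurface in a projective manifold with the same property.
\end{lemma}

\begin{proof}
Embed $X$ in the hyperplane at infinity of $\PP^k\supset\C^k$. Let $\hat X\subset X\times\PP^k$ be the $\PP^1$-bundle of pairs $(x,z)$ such that $z$ lies on the line joining $0$ to $x$. The projection $\hat X\to\PP^k$ is an immersion outside $X\times\{0\}$.

Let $W$ be a projective manifold of dimension $k$ with negative bisectional curvature (\S\ref{mohsen}), and let $f\colon W\to\PP^k$ be a finite map. After composing $f$ with a general automorphism, $0$ is a regular value and, by \cite{Kle74},
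$$
X'=\{(x,w)\in X\times W\mid(x,f(w))\in\hat X\}
$$
is smooth of dimension $\dim X+1$. It contains $X\times f^{-1}(0)$. For the metric induced by the product metric,
$$
\theta(v,\xi)=\theta_X(v_1,\xi_1)+\theta_W(v_2,\xi_2)-|\mathrm{II}(v,\xi)|^2,
$$
where the indices denote the two components and $\mathrm{II}(v,\xi)$ is $\nabla_v\xi$ modulo $T_{X'}$.

For $v,\xi\ne0$, the sum of the first two terms is negative, unless one of the vectors is tangent to the factor $X$ and the other to the factor $W$. This can happen only along $X\times f^{-1}(0)$. There, we use $f$ as a chart of $W$, and $X'$ is parametrized by $(x,\lambda)\mapsto(x,\lambda\,\iota(x))$, where $\iota$ is a local lifting of the embedding to $\C^k\setminus\{0\}$. The two vectors are $(u,0)$ and, up to a factor, $(0,\iota(x))$. Since the connection is a product, in either order $\mathrm{II}$ is the class of $(0,d\iota(u))$. It is nonzero, because $d\iota(u)\notin\C\,\iota(x)$. So $X'$ has negative bisectional curvature, and we take a component containing a copy of $X$.
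\end{proof}

This completes the proof of Theorem \ref{main}.

\subsubsection{Comparison with the surfaces of \cite{BG26}}

Broder and Gaussier work over a base of genus at least two, following the adiabatic construction of Cheung \cite{Che89}. Their obstruction is the inequality $c_1^2\ge c_2/3$, which holds when the K\"ahler--Einstein metric has negative holomorphic sectional curvature.

No inequality between Chern numbers could replace Theorem \ref{obstruction} in our argument. Indeed, $X_t$ has the same bidegree as the surfaces $X^\flat$ built from a curve of degree $N+1$, and on these the K\"ahler metric $g_c$ is negative. What the obstruction detects is that $X_t$ is close to $X_0$. Since it is proved by compactness, it gives no explicit bound for $t$.

\end{document}
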